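\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,cite,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\let\eps\varepsilon
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\II}{\mathbb I}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\OO}{\mathcal O}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F_\eps}
\newcommand{\DD}{\mathcal D_\eps}
\newcommand{\bph}{{\boldsymbol\varphi}}
\newcommand{\bmu}{{\boldsymbol\mu}}
\newcommand{\btau}{{\boldsymbol\tau}}
\newcommand{\ba}{{\bf a}}
\newcommand{\bv}{{\bf v}}
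\newcommand{\bh}{{\bf h}}
\newcommand{\ff}{{\bf f}}
\newcommand{\bS}{{\bf S}}
\newcommand{\bR}{{\bf R}}
\newcommand{\bH}{{\bf H}}
\newcommand{\dt}{\partial_t}
\newcommand{\res}{\mathbin{\llcorner}}

\begin{document}

\title{On the sharp interface limit of multi-component phase field systems and of a model for RNA-protein dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
A system of Cahn--Hilliard equations with a multi-well potential of Flory--Huggins type and reaction terms is studied as the interface thickness tends to zero. The leading example is a model for coexisting protein-RNA condensates. For one order parameter the limit was identified by X.~Chen through a bound on the discrepancy which is not available for systems. We show that such a bound is not needed. In every dimension $d\ge2$ and for any number of components, bounded energy and a chemical potential bounded in $W^{1,p}$, $p>d/2$, force the energy to concentrate on a rectifiable hypersurface with density bounded from below. The limit stress is tangential and uniformly positive. For critical points this extends a planar theorem of Bethuel to all dimensions. In dimensions two and three we deduce subsequential convergence to a generalized solution of the multi-phase Mullins--Sekerka problem with reactions, as long as all phases are present. No convergence of the energies is assumed. We also show that the vectorial Allen--Cahn equation converges, in every dimension, to a rectifiable flow which obeys an inequality of Brakke type. The monotonicity formula is replaced by an inequality for matrix fields concentrated on sets with small projections.
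\end{abstract}

\section{Introduction}

Several kinds of biomolecular condensates can coexist in one cell, as liquid droplets with distinct compositions and thin boundaries. The model of \cite{GFGN} explains their formation through a protein $P$ which binds to two RNA species $\bR=(R_1,R_2)$. The resulting complexes, with volume fractions $\bph=(\varphi_1,\varphi_2)$, demix from each other and from the solvent $\varphi_0=1-\varphi_1-\varphi_2$. Grasselli, Scarpa and Signori \cite{GSS} proved that the model has global weak solutions (see also \cite{GSS2}, and \cite{GLNS} for related models). Here we ask whether such solutions describe droplets in a geometric sense. When the interfaces become thin, does the energy collect on surfaces, and do these surfaces carry a tension which balances the chemical potential?

Let $\Omega\subset\R^d$ be a smooth bounded domain and $Q:=\Omega\times(0,T)$. With unit mobilities, and in the scaling which keeps surface tensions of order one, the system is
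\begin{alignat}{2}
&\dt\bph-\Delta\bmu=\bS &&\qquad\text{in }Q,\label{S1}\\
&\bmu=-\eps\Delta\bph+\eps^{-1}\nabla W(\bph)&&\qquad\text{in }Q,\label{S2}\\
&\dt P-\Delta P=-S_1-S_2,\qquad \dt\bR-\Delta\bR=-\bS&&\qquad\text{in }Q,\label{S3}
\end{alignat}
with homogeneous Neumann conditions for all the unknowns and with
\begin{equation}\label{S4}
\bS=(S_1,S_2)=(c_1PR_1-c_2\varphi_1,\;c_3PR_2-c_4\varphi_2),\qquad c_i>0 .
\end{equation}
Up to an affine function, which only shifts $\bmu$, the potential is
\begin{equation}\label{FH}
W(\bph)=\sum_{i=0}^2\varphi_i\ln\varphi_i+\sum_{0\le i<j\le2}\chi_{ij}\varphi_i\varphi_j .
\end{equation}
The affine function is chosen so that $W\ge0$ vanishes exactly at the coexisting compositions $\ba_i$. Formal asymptotics as in \cite{BGS} predict that $\Omega$ splits into regions $\{\bph=\ba_i\}$, in which $-\Delta\bmu=\bS$. On the interface between two regions one expects
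\begin{equation}\label{MS}
(\ba_i-\ba_j)V=[\partial_n\bmu],\qquad \sigma_{ij}\kappa=(\ba_i-\ba_j)\cdot\bmu ,
\end{equation}
and the tensions $\sigma_{ij}$ should balance at junctions. Here $n$ points from the $i$-th region to the $j$-th, $V$ is the normal velocity, $\kappa=\div n$, and $[\cdot]$ is the jump in the direction $n$. This is the multi-phase Mullins--Sekerka problem with sources.

For a scalar order parameter such limits are well understood. Chen \cite{Chen} proved that the Cahn--Hilliard equation converges, globally in time, to a varifold solution. Rectifiability of the limit energy was established in \cite{HT,Ton,RT,RS} under various bounds on the chemical potential. Ilmanen \cite{Ilm} showed that the Allen--Cahn equation converges to a Brakke flow. All these works rest on the fact that the discrepancy $\frac\eps2|\nabla\varphi|^2-\frac1\eps W(\varphi)$ is asymptotically nonpositive. This comes from the maximum principle, as in Modica's inequality, and leads to a monotonicity formula.

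For systems Modica's inequality is false \cite{Smy}. The $\Gamma$-limit of the energy is classical \cite{Bal}, but it says nothing about non-minimizing states. Convergence of the vectorial Allen--Cahn equation has been proved assuming that the energies converge \cite{LS}, or for special potentials while a strong solution exists \cite{FM}. The closest result to ours is due to Bethuel \cite{Bet}. He proved that critical points with bounded energy concentrate on a stationary rectifiable varifold when $d=2$. His argument is planar. We are not aware of a counterpart for $d\ge3$, nor of a version of Chen's theorem for systems.

We provide both. Theorem~\ref{THM:MAIN} describes the limit interfaces in every dimension, for any number of components and for possibly singular potentials. Theorem~\ref{THM:CH} and Corollary~\ref{COR:RNA} give the sharp interface limit of \eqref{S1}--\eqref{S4} for $d\in\{2,3\}$. The strict separation property, which is the main obstacle in \cite{GSS} when $d=3$, is never used.

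The proof starts from an elementary observation: the stress tensor may have a negative eigenvalue, but its trace on every two-dimensional plane is at least $2W/\eps$. Proposition~\ref{PROP:KEY} shows that a field of this kind, with controlled divergence, cannot live on a set whose projections on hyperplanes are small. A transition region of small energy is such a set. This gives a decay estimate which takes the place of the monotonicity formula.

Two ideas behind Proposition~\ref{PROP:KEY} come from elsewhere. One step, Lemma~\ref{LEM:POS}, is an instance of Bouchitt\'e's vanishing mass conjecture \cite{Bou}, and we recall the device of following barycenters along the heat flow from work of Gennaioli and Rindler \cite{GR} on that conjecture. We need a variant, and we prove it in full. Projecting a stress field in the absence of monotonicity goes back to Almgren, see \cite{DP}. Related qualitative results for a single measure are in \cite{DR,ADHR}.

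The main results are stated in Section~\ref{SEC:RES} and proved in Sections~\ref{SEC:MAIN} and~\ref{SEC:CH}. Section~\ref{SEC:AC} treats Allen--Cahn systems. Proposition~\ref{PROP:KEY} is proved in Appendix~\ref{APP}.

Some questions remain open. Our initial data have bounded energy, so the nucleation stage which follows the pure phase datum of \cite{GSS} is not covered. As in \cite{Chen}, we do not prove that the limit is unique or classical, and we describe it only in the interior of $\Omega$. Finally, we cannot exclude fast oscillations in time of the excess energy. For the Cahn--Hilliard flow, the limit at a given time is therefore an average of rectifiable states which share the same phases.

\section{Notation and main results}\label{SEC:RES}

\subsection{Notation}

Throughout, $d\ge2$ and $\bph$ has $N\ge1$ components. We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, $v_\Omega$ for the mean of $v$, and $|E|$ for Lebesgue measure in the relevant dimension. The map $\pi_k:\R^d\to\R^{d-1}$ deletes the $k$-th coordinate. Measures converge weakly$^*$ in $C_0(\Omega)^*$, and $\eps\to0$ always refers to a sequence.

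A symmetric matrix $A$ has Euclidean norm $|A|$ and eigenvalues $\lambda_1(A)\le\lambda_2(A)\le\dots$ Inequalities between matrices are meant in the sense of quadratic forms. We set
\[
\ell(A):=\tfrac12\big(\lambda_1(A)+\lambda_2(A)\big)=\tfrac12\min\{\xi\cdot A\xi+\xi'\cdot A\xi':\ \xi,\xi'\text{ orthonormal}\}.
\]
This function is concave and positively homogeneous. The energy, the potential energy and the stress of $\bph$ have densities
\[
\nu_\eps:=\frac\eps2|\nabla\bph|^2+\frac{W(\bph)}\eps,\qquad
\zeta_\eps:=\frac{W(\bph)}\eps,\qquad
\TT_\eps:=\nu_\eps\II-\eps\,\nabla\bph^{\top}\nabla\bph .
\]
We use the same symbols for the corresponding measures. For every unit vector $\xi$,
\begin{equation}\label{alg}
\nu_\eps-\xi\cdot\TT_\eps\xi=\eps|\partial_\xi\bph|^2,\qquad
\ell(\TT_\eps)\ge\zeta_\eps,\qquad
\tr\TT_\eps=(d-2)\nu_\eps+2\zeta_\eps ,
\end{equation}
and $|\TT_\eps|\le(\sqrt d+2)\nu_\eps$.

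\subsection{Main result}

We make the following assumptions on the potential.
\begin{enumerate}[label={\bf A\arabic*},ref={\bf A\arabic*}]
\item\label{A1} $\OO\subset\R^N$ is open, bounded and convex. The function $W\in C^0(\overline\OO)\cap C^2(\OO)$ is nonnegative, and $D^2W\ge-L_0\II$ in $\OO$ for some $L_0>0$.
\item\label{A2} The zero set of $W$ in $\overline\OO$ is a finite set $Z=\{\ba_1,\dots,\ba_m\}\subset\OO$, and each $D^2W(\ba_i)$ is positive definite.
\end{enumerate}
The gradient of $W$ may blow up on $\partial\OO$. Smooth potentials on $\R^N$ and uniformly bounded solutions are included by taking a large ball for $\OO$.

Let $d_i(\bv)$ be the infimum of $\int\sqrt{2W(\gamma)}\,|\gamma'|$ over the paths $\gamma$ in $\overline\OO$ from $\ba_i$ to $\bv$, and let $\sigma_{ij}:=d_i(\ba_j)$. For $\bph\in BV(\Omega;Z)$, let $\Sigma_{ij}$ be the common part in $\Omega$ of the reduced boundaries of $\{\bph=\ba_i\}$ and $\{\bph=\ba_j\}$. On a rectifiable hypersurface with unit normal $n$ we write $\PP:=\II-n\otimes n$.

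We consider the equation
\begin{equation}\label{ELL}
-\eps\Delta\bph_\eps+\eps^{-1}\nabla W(\bph_\eps)=\bmu_\eps+\bh_\eps\qquad\text{a.e. in }\Omega .
\end{equation}
A solution is understood to belong to $H^2(\Omega;\R^N)$ and to take values in $\OO$ almost everywhere. No boundary condition is imposed. The term $\bh_\eps$ is needed only in Section~\ref{SEC:AC}.

\begin{theorem}[Structure of the interfaces]\label{THM:MAIN}
Let \ref{A1}--\ref{A2} hold, let $p>d/2$, and let $\bph_\eps$ solve \eqref{ELL} with
\[
\sup_\eps\big(\nu_\eps(\Omega)+\|\bmu_\eps\|_{W^{1,p}(\Omega)}+\eps^{-1}\|\bh_\eps\|^2\big)<\infty .
\]
Along a subsequence, $\bph_\eps\to\bph\in BV(\Omega;Z)$ in $L^2$, $\bmu_\eps\rightharpoonup\bmu$ in $W^{1,p}$, and $(\nu_\eps,\zeta_\eps,\TT_\eps)\to(\nu,\zeta,\TT)$. Every such limit has the following properties, where $c_*>0$ depends only on $d$ and $W$.
\begin{enumerate}[label={\rm(\roman*)}]
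\item There is a countably $(d-1)$-rectifiable set $\Sigma\subset\Omega$ such that
\[
(\nu,\zeta,\TT)=(\theta,z,\btau)\,\Hd\res\Sigma,\qquad\theta\ge c_* .
\]
If $\bh_\eps=0$, one can take the support of $\nu$ for $\Sigma$.
\item Almost everywhere on $\Sigma$,
\[
c_*\theta\,\PP\le2z\,\PP\le\btau\le\theta\,\PP,\qquad\tr\btau=(d-2)\theta+2z .
\]
\item Up to null sets, $\Sigma_{ij}\subset\Sigma$ and $2z\theta\ge\sigma_{ij}^2$ on $\Sigma_{ij}$. In particular $\theta\ge\sigma_{ij}$ there, and $\btau=\sigma_{ij}\PP$ wherever $\theta=\sigma_{ij}$.
\item There is $\bH\in L^2(\nu;\R^d)$, with $\bH=0$ if $\bh_\eps=0$, such that for all $X\in C^1_c(\Omega;\R^d)$
\[
\int_\Sigma\btau:\nabla X\,d\Hd=\int_\Omega\bph\cdot\div(\bmu\otimes X)-\int_\Omega\bH\cdot X\,d\nu .
\]
\end{enumerate}
\end{theorem}

\begin{remark}\label{REM:BV}
If $d=2$, then $\btau=2z\PP$, and the left-hand side in {\rm(iv)} is the first variation of the rectifiable varifold with weight $2\zeta$. For $\bmu_\eps=\bh_\eps=0$ we recover the stationary varifold of \cite{Bet}. In any dimension, set
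\[
\nu_\bph:=\sum_{i<j}\sigma_{ij}\Hd\res\Sigma_{ij},\qquad\TT_\bph:=\PP\,\nu_\bph .
\]
Since $\sigma^2/\theta\ge2\sigma-\theta$, properties {\rm(i)--(iii)} give
\begin{equation}\label{excess}
0\le\TT\le\nu\II,\qquad c_*\nu\le2\zeta\le\nu,\qquad\pm(\TT-\TT_\bph)\le(\nu-\nu_\bph)\II .
\end{equation}
With $\TT_\bph$ in place of $\TT$ and $\bH=0$, {\rm(iv)} is the usual weak form of the Gibbs--Thomson law in \eqref{MS} and of the junction conditions \cite{BGS}. These therefore hold up to an error which is linear in the excess energy.
\end{remark}

\begin{remark}
Equipartition, quantization and isotropy all fail under \ref{A1}--\ref{A2}. The cause is the tangentially periodic profiles discussed in \cite{Bet}, and a twisted Bloch wall gives an explicit case. On $\R\times\mathbb C$ take $W(u,v)=\frac14(1-u^2-|v|^2)^2+\frac b2|v|^2$, with $b>0$ and $\gamma:=b+k^2<\frac12$. Then
\[
\bph_\eps(x)=\Big(\tanh\frac{\sqrt\gamma\,x_d}\eps,\ \sqrt{1-2\gamma}\;e^{ikx_1/\eps}\operatorname{sech}\frac{\sqrt\gamma\,x_d}\eps\Big)
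\]
solves \eqref{ELL} with zero right-hand side. On $\{x_d=0\}$ one finds $\theta=2\gamma^{1/2}-\frac43\gamma^{3/2}$ and $\btau=\theta\PP-2k^2(1-2\gamma)\gamma^{-1/2}e_1\otimes e_1$. So $\btau$ need not be a multiple of $\PP$ when $d\ge3$.
\end{remark}

The main tool is the following inequality, proved in Appendix~\ref{APP}.

\begin{proposition}\label{PROP:KEY}
For every $\delta\in(0,1)$ there is $\eta=\eta(d,\delta)>0$ with the following property. Let $A\in L^1(\R^d;\R^{d\times d})$ be symmetric, with $\div A\in L^1$ and $\ell(A)\ge0$ almost everywhere. Let $r>0$, and let $E$ be a bounded open set with $|\pi_kE|\le\eta r^{d-1}$ for $k=1,\dots,d$. Then, with $C$ depending only on $d$,
\[
\int_{\R^d}\ell(A)\le C\delta\int_{\R^d}\big(|A|+r|\div A|\big)+C\int_{\R^d\setminus E}|A| .
\]
\end{proposition}

\subsection{The sharp interface limit}

For the evolution problem we also assume:
\begin{enumerate}[label={\bf A\arabic*},ref={\bf A\arabic*},start=3]
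\item\label{A3} $Z$ consists of $N+1$ affinely independent points. The interior of their convex hull is denoted by $\Delta_Z$.
\end{enumerate}
For instance, let $\chi_{ij}=\chi>4\ln2$. Then \eqref{FH} is the free energy of the three-state Potts model below the critical temperature, and it satisfies \ref{A1}--\ref{A3} after its minimum is subtracted (see \cite{EW}).

Given $\bS\in L^\infty(Q)$, a weak solution of \eqref{S1}--\eqref{S2} is a pair with
\[
\bph\in H^1(0,T;(H^1)^*)\cap L^\infty(0,T;H^1)\cap L^2(0,T;H^2),\qquad\bmu\in L^2(0,T;H^1),
\]
such that $\bph\in\OO$ and \eqref{S2} hold almost everywhere, $\partial_n\bph=0$ on $\partial\Omega$, and
\begin{equation}\label{weak}
\langle\dt\bph,\bv\rangle+\int_\Omega\nabla\bmu:\nabla\bv=\int_\Omega\bS\cdot\bv\qquad\forall\,\bv\in H^1(\Omega;\R^N),\ \text{a.e. in }(0,T).
\end{equation}
By the chain rule for convex functionals \cite[Lemma~4.1]{RoS}, the energy $\EE_\eps(t):=\int_\Omega\nu_\eps(t)$ is absolutely continuous and
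\begin{equation}\label{enid}
\EE_\eps'+\|\nabla\bmu\|^2=\int_\Omega\bS\cdot\bmu .
\end{equation}
For constructions of solutions see \cite{EL,GSS}. The results below apply to all weak solutions.

We call $(\nu,\zeta,\TT,\bmu)$, with $\bmu\in H^1$, a \emph{sharp state} over $\bph\in BV(\Omega;Z)$ if properties (i)--(iv) hold with $\bH=0$ and with $\Sigma$ closed in $\Omega$.

\begin{theorem}[Sharp interface limit]\label{THM:CH}
Let $d\in\{2,3\}$ and let \ref{A1}--\ref{A3} hold. Let $(\bph_\eps,\bmu_\eps)$ be weak solutions of \eqref{S1}--\eqref{S2} whose sources $\bS_\eps$ are bounded in $L^\infty(Q)$ and converge to $\bS$ in $L^2(Q)$. Suppose that $\EE_\eps(0)\to\EE_0<\infty$ and $(\bph_\eps(0))_\Omega\to{\bf y}_0\in\Delta_Z$. Let $T'\in(0,T]$ be such that
\begin{equation}\label{present}
{\bf y}(t):={\bf y}_0+\int_0^t\bS_\Omega\in\Delta_Z\qquad\forall\,t\in[0,T'] .
\end{equation}
Then, along a subsequence,
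\begin{gather*}
\bph_\eps\to\bph\ \text{ in }C^0([0,T'];L^2),\qquad\bmu_\eps\rightharpoonup\bmu\ \text{ in }L^2(0,T';H^1),\\
(\nu_\eps,\zeta_\eps,\TT_\eps)\,dt\to(\nu^t,\zeta^t,\TT^t)\,dt\ \text{ as measures on }\Omega\times(0,T').
\end{gather*}
The functions $\bph(t)$ are bounded in $BV(\Omega;Z)$, and \eqref{weak} holds on $(0,T')$. For almost every $t$, the quadruple $(\nu^t,\zeta^t,\TT^t,\bmu(t))$ is the barycenter of a probability measure concentrated on sharp states over $\bph(t)$. It satisfies \eqref{excess} and
\begin{gather}
\int_\Omega\nabla X:d\TT^t=\int_\Omega\bph(t)\cdot\div(\bmu(t)\otimes X)\qquad\forall\,X\in C^1_c(\Omega;\R^d),\label{GT}\\
\nu^t(\Omega)+\int_0^t\|\nabla\bmu\|^2\le\EE_0+\int_0^t\!\!\int_\Omega\bS\cdot\bmu .\label{enlim}
\end{gather}
\end{theorem}

Equation \eqref{weak} contains the first law in \eqref{MS}, and \eqref{GT} is the generalized form of the second. Condition \eqref{present} says that the reactions have not exhausted any phase. It always holds for small $T'$, and for $T'=T$ when $\bS=0$.

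\begin{corollary}\label{COR:RNA}
Let $d\in\{2,3\}$ and let \eqref{FH}, minus an affine function, satisfy \ref{A1}--\ref{A3}. Consider weak solutions of \eqref{S1}--\eqref{S4} with $\bph_\eps(0)$ as in Theorem~\ref{THM:CH}. Suppose that $P_\eps$ and $\bR_\eps$ are nonnegative, with initial data bounded in $L^\infty(\Omega)$. Then, along a subsequence, the means $(\bph_\eps)_\Omega$ converge uniformly to some ${\bf y}$. On any $[0,T']$ on which ${\bf y}\in\Delta_Z$, a further subsequence satisfies the conclusions of Theorem~\ref{THM:CH} and $(P_\eps,\bR_\eps)\to(P,\bR)$ in $L^2$. The limit solves \eqref{S3}--\eqref{S4} weakly, with Neumann conditions.
\end{corollary}

\section{Proof of Theorem~\ref{THM:MAIN}}\label{SEC:MAIN}

We first show that the potential controls the energy, and that most of the energy lies in a controlled number of cubes of side $\eps$. Estimates of this kind also appear in \cite{Chen,Bet}. Proposition~\ref{PROP:KEY} turns them into a decay estimate, and hence into a lower density bound. A second application of the proposition gives rectifiability.

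\subsection{Preliminary estimates}

Until Subsection~\ref{SS:DENS} we drop the index from $\bph_\eps,\bmu_\eps,\bh_\eps$, and the constants $c,C>0$ depend only on $d$ and $W$. We set
\[
\ff:=\bmu+\bh,\qquad\FF(D):=\eps\int_D|\ff|^2,\qquad\varrho(\bv):=\dist(\bv,Z).
\]
By \ref{A1}--\ref{A2},
\begin{equation}\label{Wprop}
c\varrho^2\le W\le C\varrho^2,\qquad(\nabla W(\bv)-\nabla W(\bv'))\cdot(\bv-\bv')\ge-L_0|\bv-\bv'|^2 .
\end{equation}
Fix $s_0\in(0,1)$ such that the balls $B_{4s_0}(\ba_i)$ are disjoint and contained in $\OO$, and $\nabla W(\bv)\cdot(\bv-\ba_i)\ge cW(\bv)$ on the $i$-th ball.

Equation \eqref{ELL} shows that $\nabla W(\bph)\in L^2$. For the convex function $\widehat W:=W+\frac{L_0}2|\cdot|^2$ we have
\[
0\le\widehat W(\bv')-\widehat W(\bv)-\nabla\widehat W(\bv)\cdot(\bv'-\bv)\le(\nabla\widehat W(\bv')-\nabla\widehat W(\bv))\cdot(\bv'-\bv).
\]
Applied to difference quotients, this gives $W(\bph)\in W^{1,1}$ with the usual chain rule. Hence
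\begin{equation}\label{divT}
\div\TT_\eps=\nabla\bph^\top\ff .
\end{equation}
To remove $\nabla\bph^\top\bmu$ from the right-hand side we add a nonnegative pressure. With $C_0:=\sup_\OO|\bv|$, let
\[
q_\eps:=C_0|\bmu|-\bph\cdot\bmu\in[0,2C_0|\bmu|],\qquad\widetilde\TT_\eps:=\TT_\eps+q_\eps\II .
\]
Then
\begin{equation}\label{Ttilde}
\ell(\widetilde\TT_\eps)\ge\zeta_\eps,\qquad|\div\widetilde\TT_\eps|\le2C_0|\nabla\bmu|+|\bh||\nabla\bph| .
\end{equation}

The change of variables $x=\eps y$ turns \eqref{ELL} into the same equation with $\eps=1$, and multiplies $\nu_\eps,\zeta_\eps,\FF$ by $\eps^{1-d}$. We may therefore take $\eps=1$ in the next two proofs.

\begin{lemma}\label{LEM:POT}
If the $3\eps$-neighborhood $D'$ of a ball $D$ lies in $\Omega$, then
\[
\nu_\eps(D)\le C\big(\zeta_\eps(D')\,\nu_\eps(D')\big)^{1/2}+C\FF(D').
\]
\end{lemma}

\begin{proof}
We claim that for each ball $B_2\subset\Omega$ there is $\ba\in Z$ with
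\begin{equation}\label{onewell}
\int_{B_2}|\bph-\ba|^2\le C\int_{B_2}\big(W(\bph)+\sqrt{W(\bph)}\,|\nabla\bph|\big).
\end{equation}
This is clear if $\varrho(\bph)\ge s_0$ on half of $B_2$, because $\bph$ is bounded. Otherwise some set $\{|\bph-\ba|<s_0\}$ fills at least the fraction $1/(2m)$ of $B_2$. The function $w:=\min\{(|\bph-\ba|-s_0)_+,s_0\}$ vanishes on that set, so $\int_{B_2}w\le C\int_{B_2}|\nabla w|$. Since $|\nabla w|\le C\sqrt{W(\bph)}|\nabla\bph|$ and $|\bph-\ba|^2\le C(W(\bph)+w)$, the claim follows.

Now test \eqref{ELL} by $\phi^2(\bph-\ba)$, where $\phi$ is a cut-off between $B_1$ and $B_2$. By \eqref{Wprop} and \eqref{onewell},
\[
\int_{B_1}\nu_\eps\le C\int_{B_2}\big(|\bph-\ba|^2+|\ff|^2\big)\le C\int_{B_2}\big(\sqrt{\zeta_\eps\nu_\eps}+|\ff|^2\big).
\]
Integrate over all centers at distance less than $1$ from $D$, and use the Cauchy--Schwarz inequality.
\end{proof}

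\begin{lemma}\label{LEM:CUBES}
Let $\delta\in(0,s_0)$, $\beta:=\delta^{d+2}/(12d)$, $B_{2r}\subset\Omega$ and $\eps\le\beta r$. Let $E$ be the union of the open cubes $K$ of the grid $\eps\mathbb Z^d$ which meet $B_r$ and satisfy $(\nu_\eps+\FF)(3K)\ge\beta\eps^{d-1}$. Then
\[
|\pi_kE|\le3^d\beta^{-1}(\nu_\eps+\FF)(B_{2r}),\qquad
\nu_\eps(B_r\setminus E)\le C\delta\,\nu_\eps(B_{2r})+C\delta^{-1}\FF(B_{2r}).
\]
\end{lemma}

\begin{proof}
The first bound follows by counting the cubes, since the concentric cubes $3K$ lie in $B_{2r}$ and overlap at most $3^d$ times. For the second we treat separately the points where $\varrho(\bph)<\delta$ and those where $\varrho(\bph)\ge\delta$.

Fix $\ba\in Z$ and put
\[
s:=|\bph-\ba|,\qquad b(s):=\min\{s,\ \delta,\ \delta(2-s/s_0)_+\},\qquad\bv:=\frac{b(s)}s(\bph-\ba).
\]
The function $b(s)/s$ is nonincreasing and $|\nabla s|\le|\nabla\bph|$. It follows that
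\[
\nabla\bv:\nabla\bph\ge\big(1_{\{s<\delta\}}-\delta/s_0\big)|\nabla\bph|^2 .
\]
Moreover $\nabla W(\bph)\cdot\bv\ge c\,1_{\{s<\delta\}}W(\bph)$ and $|\bv|\le C\sqrt{W(\bph)}$. Test \eqref{ELL} by $\phi\bv$, with $\phi$ a cut-off between $B_r$ and $B_{2r}$, and sum over the wells. Since $1/r\le\delta$, we obtain
\begin{equation}\label{near}
\nu_\eps(B_r\cap\{\varrho(\bph)<\delta\})\le C\delta\,\nu_\eps(B_{2r})+C\delta^{-1}\FF(B_{2r}).
\end{equation}

Next, let $K$ be a cube which meets $B_r$ and was not selected. Difference quotients and the second inequality in \eqref{Wprop} give the interior estimate $\int_K|D^2\bph|^2\le C\int_{3K}(|\nabla\bph|^2+|\ff|^2)$. So $w:=|\nabla\bph|+\varrho(\bph)$ satisfies
\[
\|w\|^2_{L^{2d/(d-1)}(K)}\le C\|w\|^2_{H^1(K)}\le C(\nu_\eps+\FF)(3K).
\]
On the other hand, $|K\cap\{\varrho(\bph)\ge\delta\}|\le C\beta\delta^{-2}\le C\delta^d$. By H\"older's inequality,
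\[
\nu_\eps(K\cap\{\varrho(\bph)\ge\delta\})\le C\delta(\nu_\eps+\FF)(3K).
\]
Summing over these cubes and adding \eqref{near} ends the proof.
\end{proof}

\subsection{Decay of the energy}

We measure the forcing on a ball by
\[
\DD(B_r):=\FF(B_r)+\int_{B_r}\big(|\bmu|+r|\nabla\bmu|+r|\bh||\nabla\bph|\big).
\]

\begin{lemma}\label{LEM:DECAY}
There is $\eta_0\in(0,1/(24d)]$, depending only on $d$ and $W$, with the following property. If $B_r\subset\Omega$ and
\[
\eps\le\eta_0r,\qquad\nu_\eps(B_r)\le\eta_0r^{d-1},\qquad\DD(B_r)\le\eta_0\,\nu_\eps(B_r),
\]
then $\nu_\eps(B_{r/8})\le8^{-d}\nu_\eps(B_r)$.
\end{lemma}

\begin{proof}
Let $\delta\in(0,s_0)$, to be fixed below. Take $\beta$ from Lemma~\ref{LEM:CUBES} and $\eta\le1$ from Proposition~\ref{PROP:KEY}, and set $\eta_0:=3^{-d}\beta\eta/2$. Note that $\eta_0\le\delta^2$. Lemma~\ref{LEM:CUBES}, applied with radius $r/2$, gives an open set $E$ with
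\[
|\pi_kE|\le\eta r^{d-1},\qquad\nu_\eps(B_{r/2}\setminus E)\le C\delta\,\nu_\eps(B_r).
\]
Let $A:=\phi\widetilde\TT_\eps$, where $\phi$ is a cut-off between $B_{r/4}$ and $B_{r/2}$. By \eqref{Ttilde} and the bound on $\DD$,
\[
\ell(A)\ge\phi\zeta_\eps,\qquad\int(|A|+r|\div A|)\le C\nu_\eps(B_r),\qquad\int_{\R^d\setminus E}|A|\le C\delta\,\nu_\eps(B_r).
\]
Proposition~\ref{PROP:KEY} yields $\zeta_\eps(B_{r/4})\le C\delta\,\nu_\eps(B_r)$. Then Lemma~\ref{LEM:POT} gives $\nu_\eps(B_{r/8})\le C\sqrt\delta\,\nu_\eps(B_r)$. We fix $\delta$ so that $C\sqrt\delta\le8^{-d}$.
\end{proof}

\subsection{Compactness and the lower density bound}\label{SS:DENS}

From now on $C$ may also depend on $\Omega$, $p$ and the bounds in Theorem~\ref{THM:MAIN}. We may assume $p<d$, and we set $\alpha:=2-d/p\in(0,1)$. Choose a smooth map $\Pi:\R^N\to\R^N$ which equals $\ba_i$ near each $\ba_i$. Then
\begin{equation}\label{Pi}
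\|\bph_\eps-\Pi(\bph_\eps)\|^2+\|\varrho(\bph_\eps)\|^2\le C\eps\,\nu_\eps(\Omega),\qquad\|\nabla\Pi(\bph_\eps)\|_{L^1}\le C\nu_\eps(\Omega).
\end{equation}
This gives the compactness of $\bph_\eps$, and the other convergences are immediate. The Sobolev exponent of $p$ exceeds $d\ge2$, so $\bmu_\eps\to\bmu$ in $L^2$ and $\FF(\Omega)\to0$. Passing to the limit in Lemma~\ref{LEM:POT} on balls with $\nu$-null boundary, and differentiating, we find
\begin{equation}\label{nuzeta}
c_*\nu\le2\zeta
\end{equation}
for some $c_*=c_*(d,W)>0$.

The measures $\gamma_\eps:=|\bh_\eps||\nabla\bph_\eps|+2|\bh_\eps|^2$ have bounded mass. The H\"older and Sobolev inequalities give
\begin{equation}\label{Dbound}
\DD(B_r)\le C_1r^{d-1+\alpha}+r\gamma_\eps(B_r)\qquad\text{for }\eps\le r\le1 .
\end{equation}
Fix a ball $B$ of radius $R\le1$ with $2B\Subset\Omega$, and a number $L\ge1$. Let
\[
U_\eps:=\{x\in B:\ \gamma_\eps(B_r(x))\le L\nu_\eps(B_r(x))\ \text{ for all }r\le R\}.
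\]
Besicovitch's covering theorem shows that $\nu_\eps(B\setminus U_\eps)\le C/L$.

Let $x\in U_\eps$ and $\vartheta(r):=r^{1-d}\nu_\eps(B_r(x))$. Suppose that $\eps/\eta_0\le r\le\min\{R,\eta_0/(2L)\}$ and $\vartheta(r)\le\eta_0$. If $C_1r^\alpha\le\frac{\eta_0}2\vartheta(r)$, then Lemma~\ref{LEM:DECAY} applies by \eqref{Dbound}. If not, we use $\vartheta(r/8)\le8^{d-1}\vartheta(r)$. In both cases
\[
\vartheta(r/8)\le\max\{\vartheta(r)/8,\ C_2r^\alpha\},\qquad C_2:=8^dC_1/\eta_0 .
\]
Choose $r_0\le\min\{R,\eta_0/(2L)\}$ with $8C_2r_0^\alpha\le\eta_0$. If $r\le r_0$ and $\vartheta(r)\le\eta_0$, induction gives $\vartheta(8^{-j}r)\le8^{-\alpha j}\eta_0$ as long as $8^{-j}r\ge\eps/\eta_0$. At the last such radius $r'$ we have $\eps/\eta_0\le r'<8\eps/\eta_0$. Using \eqref{Dbound} once more, we get
\begin{equation}\label{micro}
(\nu_\eps+\FF)(B_{r'}(x))\le C(\eps/r)^\alpha\eps^{d-1}.
\end{equation}

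Now fix $\delta$ and let $E_\eps$ be the set given by Lemma~\ref{LEM:CUBES} for the ball $B$. If $x$ lies in a grid cube $K$, then $3K\subset B_{r'}(x)$. So \eqref{micro} excludes $x\in E_\eps$ when $\eps$ is small in terms of $r$ and $\delta$. In other words, for each $r\le r_0$ and all small $\eps$,
\[
\nu_\eps(B_r(x))>\eta_0r^{d-1}\qquad\forall\,x\in U_\eps\cap E_\eps .
\]
Hence all accumulation points of the sets $U_\eps\cap E_\eps$, as $\eps\to0$, lie in the compact set
\[
\Sigma_L:=\{x\in\overline B:\ \nu(\overline{B_r(x)})\ge\eta_0r^{d-1}\ \text{ for all }r\le r_0\}.
\]
It follows that
\[
\nu(B\setminus\Sigma_L)\le\limsup_{\eps\to0}\nu_\eps\big(B\setminus(U_\eps\cap E_\eps)\big)\le C/L+C\delta .
\]
Letting $\delta\to0$ and $L\to\infty$, we conclude that $\nu$ is concentrated on
\[
\Sigma:=\{x\in\Omega:\ \liminf_{r\to0}r^{1-d}\nu(B_r(x))\ge\eta_0\}.
\]
By the density theorem \cite[Thm.~6.9]{Mat}, after decreasing $c_*$,
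\begin{equation}\label{Hle}
c_*\Hd\res\Sigma\le\nu .
\end{equation}
If $\bh_\eps=0$, then $U_\eps=B$ and $\nu(B\setminus\Sigma_1)=0$. In this case $\Sigma$ is the support of $\nu$.

\subsection{Rectifiability}

Let $q:=C_0|\bmu|-\bph\cdot\bmu$ and $\widetilde\TT:=\TT+q\II$. By \eqref{Ttilde}, $\div\widetilde\TT$ is a finite measure. Also $\int_{B_r}q\le Cr^{d-1+\alpha}$. The definition of $\Sigma$ and differentiation of measures then give, for $\nu$-almost every $x$ and as $r\to0$,
\begin{equation}\label{small}
\int_{B_r(x)}q+r|\div\widetilde\TT|(B_r(x))=o\big(\nu(B_r(x))\big).
\end{equation}

We claim that $\nu(F)=0$ for every compact, purely $(d-1)$-unrectifiable set $F\subset\Sigma$. By \eqref{Hle}, $F$ has finite $\Hd$ measure. The Besicovitch--Federer theorem \cite[Thm.~18.1]{Mat} states that the projection of such a set on almost every hyperplane is null. After a rotation we may thus assume $|\pi_kF|=0$ for all $k$.

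Suppose that $\nu(F)>0$. Choose $x\in F$ at which \eqref{small} holds and $\nu(B_r\setminus F)=o(\nu(B_r))$, where $B_r=B_r(x)$. There are arbitrarily small radii with
\begin{equation}\label{doubling}
\nu(B_r)\le2^d\nu(B_{r/2}).
\end{equation}
Indeed, otherwise $\nu(B_r)=O(r^d)$, which contradicts $x\in\Sigma$.

Let $\phi$ be a cut-off between $B_{r/2}$ and $B_r$, and let $k_s$ be a mollifier supported in $B_s(0)$. Put $A:=k_s*(\phi\widetilde\TT)$ and $E:=F+B_s(0)$. By \eqref{Ttilde} and the concavity of $\ell$, we have $\ell(A)\ge k_s*(\phi\zeta)$. Since $F$ is compact, $|\pi_kE|\to0$ as $s\to0$. Moreover $\int_{\R^d\setminus E}|A|\le|\widetilde\TT|(B_r\setminus F)$. So Proposition~\ref{PROP:KEY} and \eqref{small} give, for every $\delta$,
\[
\zeta(B_{r/2})\le C\delta\,\nu(B_r)+o(\nu(B_r)).
\]
For small $\delta$ and $r$ this contradicts \eqref{nuzeta} and \eqref{doubling}. The claim is proved.

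Sets of zero $\Hd$ measure are purely unrectifiable, so inner regularity gives $\nu\ll\Hd\res\Sigma$. In the same way the purely unrectifiable part of $\Sigma$ is $\nu$-null, hence $\Hd$-null by \eqref{Hle}. Since $\zeta+|\TT|\le C\nu$, property (i) follows.

\subsection{Identifying the stress}

\noindent{\sc Tangentiality.}
At almost every $x\in\Sigma$, the rescaled measures $r^{1-d}\widetilde\TT(x+r\,\cdot)$ converge to $\btau(x)\Hd\res n(x)^\perp$. This follows from (i) and \eqref{small}, which also show that the limit is divergence free. Testing by $y\mapsto(y\cdot n)\phi(y)\xi$ gives $\btau n=0$. The relations \eqref{alg} pass to the limit as
\[
\btau\le\theta\II,\qquad\ell(\btau)\ge z,\qquad\tr\btau=(d-2)\theta+2z .
\]
For a unit tangent vector $\xi$, the second one gives $\xi\cdot\btau\xi=\xi\cdot\btau\xi+n\cdot\btau n\ge2z$. Together with \eqref{nuzeta}, this proves (ii).

\smallskip\noindent{\sc Surface tensions.}
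For every unit vector $\xi$ and every $s>0$,
\[
|\partial_\xi d_i(\bph_\eps)|\le\sqrt{2W(\bph_\eps)}\,|\partial_\xi\bph_\eps|\le s\zeta_\eps+\frac1{2s}(\nu_\eps-\xi\cdot\TT_\eps\xi).
\]
Lower semicontinuity and $\TT\ge0$ yield $\sigma_{ij}|\xi\cdot n|\,\Hd\res\Sigma_{ij}\le s\zeta+\nu/(2s)$. Let $\xi$ and $s$ run through countable dense sets. We find that $\Sigma_{ij}\subset\Sigma$ up to a null set, and that $\sigma_{ij}\le\sqrt{2z\theta}$ on $\Sigma_{ij}$. With (ii), this gives (iii).

\smallskip\noindent{\sc Balance of forces.}
By \eqref{divT},
\begin{equation}\label{stressid}
\int_\Omega\TT_\eps:\nabla X=\int_\Omega\bph_\eps\cdot\div(\bmu_\eps\otimes X)-\int_\Omega\bh_\eps\cdot(\nabla\bph_\eps)X .
\end{equation}
The last term is at most $C(\int|X|^2\nu_\eps)^{1/2}$ in absolute value. Letting $\eps\to0$ and using the Riesz theorem in $L^2(\nu)$ gives (iv). The proof of Theorem~\ref{THM:MAIN} is complete.

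\section{Proof of Theorem~\ref{THM:CH}}\label{SEC:CH}

\subsection{Estimating the chemical potential}

Because of the source, \eqref{enid} is useful only if the mean of $\bmu$ is controlled. We adapt the argument of \cite{Chen}. We also track the dependence on the energy, which must be almost linear if the bound is to hold on the whole of $[0,T']$.

\begin{lemma}\label{LEM:MEAN}
Let $\mathcal K\subset\Delta_Z$ be compact. There are $c_0,C>0$, independent of $\eps$, with the following property. Let $\bph$ solve \eqref{S2} in $\Omega$, with $\bmu\in H^1$, $\partial_n\bph=0$ and $\bph_\Omega\in\mathcal K$. If $\EE:=\nu_\eps(\Omega)\le c_0/\eps$, then
\[
|\bmu_\Omega|\le C(2+\EE)\ln(2+\EE)+C\|\nabla\bmu\| .
\]
\end{lemma}

\begin{proof}
Write $\bmu_\Omega=|\bmu_\Omega|{\bf e}$ with $|{\bf e}|=1$, and put $v:={\bf e}\cdot(\bph-\bph_\Omega)$. Replacing $\bph$ by the nearest well changes it by at most $C\sqrt{c_0}$ in $L^2$. The volume fractions of a $Z$-valued function are the barycentric coordinates of its mean. For small $c_0$ they are therefore bounded from below. Since $Z$ lies in no hyperplane, we obtain $\|v\|^2\ge2c'$, with $c'>0$ independent of ${\bf e}$.

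Extend ${\bf e}\cdot\Pi(\bph)$ across $\partial\Omega$ by reflection and mollify it at scale $s<1/2$. By \eqref{Pi}, the resulting function $w$ satisfies
\[
\|w\|_{L^\infty}+s^{1/2}\|w\|_{C^{1/2}}\le C,\qquad\|w-{\bf e}\cdot\bph\|_{L^1}\le Cs(1+\EE)+C\sqrt{c_0}.
\]
Choose $s:=c_0/(2+\EE)$ and decrease $c_0$, so that $\int_\Omega vw\ge c'$.

Let $X:=\nabla\psi$, where $\Delta\psi=w-w_\Omega$ and $\partial_n\psi=0$. Then $\|X\|_{H^1}\le C$. For the Neumann problem in a smooth domain, bounded data give second derivatives in $BMO(\Omega)$ \cite{CDS}. So the averages of $\nabla X$ on the sets $\Omega\cap B_s(x)$, $x\in\Omega$, are bounded by $C\ln(1/s)$. By the Schauder estimates, the oscillation of $\nabla X$ on these sets is at most $C$. Hence $\|\nabla X\|_{L^\infty}\le C\ln(2+\EE)$.

Identity \eqref{stressid} holds for this $X$, because $X\cdot\TT_\eps n=0$ on $\partial\Omega$. It reads
\[
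|\bmu_\Omega|\int_\Omega vw=\int_\Omega\TT_\eps:\nabla X-\int_\Omega\bph\cdot\div\big((\bmu-\bmu_\Omega)\otimes X\big).
\]
The Poincar\'e--Wirtinger inequality ends the proof.
\end{proof}

By \eqref{weak}, $(\bph_\eps)_\Omega\to{\bf y}$ uniformly. For small $\eps$ these means stay in a compact subset of $\Delta_Z$ on $[0,T']$. As long as $\EE_\eps\le c_0/\eps$, identity \eqref{enid} and Lemma~\ref{LEM:MEAN} give
\[
\EE_\eps'+\tfrac12\|\nabla\bmu_\eps\|^2\le C(2+\EE_\eps)\ln(2+\EE_\eps).
\]
This bounds $\ln\ln(2+\EE_\eps)$ from above, independently of $\eps$. The threshold $c_0/\eps$ is thus never reached when $\eps$ is small, and
\begin{equation}\label{apriori}
\sup_{[0,T']}\EE_\eps+\|\bmu_\eps\|_{L^2(0,T';H^1)}+\|\dt\bph_\eps\|_{L^2(0,T';(H^1)^*)}\le C .
\end{equation}

\subsection{Passing to the limit}\label{SS:LIM}

By \eqref{apriori}, a subsequence satisfies $\bmu_\eps\rightharpoonup\bmu$ in $L^2(0,T';H^1)$ and $\bph_\eps\to\bph$ in $C^0([0,T'];(H^1)^*)$. By \eqref{Pi}, every sequence $\bph_\eps(t_\eps)$ is precompact in $L^2$, with limits in a fixed bounded subset of $BV(\Omega;Z)$. So the convergence holds in $C^0([0,T'];L^2)$, and \eqref{weak} passes to the limit.

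Consider the maps
\[
Y_\eps(t):=\big(\nu_\eps(t),\zeta_\eps(t),\TT_\eps(t),\bmu_\eps(t),\|\bmu_\eps(t)\|_{H^1}\big).
\]
They take values in a Polish space, namely the product of a closed ball of measures with the weak$^*$ topology, of $L^2(\Omega;\R^N)$, and of $[0,\infty)$. Their laws are tight by \eqref{apriori} and Rellich's theorem. Prokhorov's theorem for Young measures \cite{Val} gives a subsequence $\eps_j$ and probability measures $\Lambda_t$ such that
\begin{equation}\label{young}
\int_0^{T'}\Phi(t,Y_{\eps_j}(t))\,dt\to\int_0^{T'}\!\!\int\Phi(t,Y)\,d\Lambda_t(Y)\,dt
\end{equation}
for every bounded $\Phi$ which is measurable in $t$ and continuous in $Y$.

Take $\Phi(t,Y)=\min\{1,\inf_{j\ge i}\dist(Y,Y_{\eps_j}(t))\}$ for $i=1,2,\dots$ We see that, for almost every $t$, each point in the support of $\Lambda_t$ is the limit of a subsequence of $Y_{\eps_j}(t)$. Along that subsequence $\bmu_\eps(t)$ is bounded in $H^1$ and $\bph_\eps(t)\to\bph(t)$. Since $2>d/2$, Theorem~\ref{THM:MAIN} shows that the first four components of the point form a sharp state over $\bph(t)$.

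By \eqref{apriori}, linear functionals of $Y_\eps$ are uniformly integrable, so \eqref{young} holds for them too. Thus the space-time limits exist and are the barycenters of $\Lambda_t$. For fixed $\bph(t)$, the relations \eqref{excess} and \eqref{GT} are linear, and they pass to the barycenter. Finally, \eqref{enlim} follows from \eqref{enid}, weak lower semicontinuity and the strong convergence of $\bS_\eps$. This proves Theorem~\ref{THM:CH}.

\subsection{Proof of Corollary~\ref{COR:RNA}}

The concentrations are nonnegative and $\bph_\eps$ lies in the simplex. So the right-hand sides in \eqref{S3} are at most $c_2+c_4$, and the maximum principle bounds $P_\eps$, $\bR_\eps$ and hence $\bS_\eps$ in $L^\infty(Q)$. The means $(\bph_\eps)_\Omega$ are then uniformly Lipschitz, and a subsequence converges uniformly.

The proof of \eqref{apriori} and of the compactness of $\bph_\eps$ used only these two facts. Moreover $(P_\eps,\bR_\eps)$ is bounded in $L^2(0,T;H^1)\cap H^1(0,T;(H^1)^*)$, and therefore precompact in $L^2(Q)$. Along a further subsequence, $\bS_\eps$ converges in $L^2(\Omega\times(0,T'))$ to the expression \eqref{S4} evaluated at the limit. Theorem~\ref{THM:CH} applies on $(0,T')$, and \eqref{S3} passes to the limit.

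\section{Allen--Cahn systems}\label{SEC:AC}

Theorem~\ref{THM:MAIN} also applies to the nonconserved flow
\begin{equation}\label{AC}
\dt\bph_\eps=\Delta\bph_\eps-\eps^{-2}\nabla W(\bph_\eps)\quad\text{in }Q,\qquad\partial_n\bph_\eps=0\quad\text{on }\partial\Omega\times(0,T).
\end{equation}
We consider solutions in $H^1(0,T;L^2)\cap L^2(0,T;H^2)$ with values in $\OO$ almost everywhere. The next result is a vectorial counterpart of \cite{Ilm}.

\begin{theorem}\label{THM:AC}
Let $d\ge2$, let \ref{A1}--\ref{A2} hold, and let $\bph_\eps$ solve \eqref{AC} with bounded initial energies. Along a subsequence, $\nu_\eps(t)\to\nu^t$ for every $t$, and $(\zeta_\eps,\TT_\eps)\,dt\to(\zeta^t,\TT^t)\,dt$. For almost every $t$, these measures have the representation in Theorem~\ref{THM:MAIN}{\rm(i)} and satisfy {\rm(ii)}. Moreover $\div\TT^t=\bH\nu^t$ with $\bH\in L^2(\nu^tdt)$, and
\begin{equation}\label{brakke}
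\int_\Omega\phi\,d\nu^{t_2}-\int_\Omega\phi\,d\nu^{t_1}\le\int_{t_1}^{t_2}\!\!\int_\Omega\big(-\phi|\bH|^2+\nabla\phi\cdot\bH\big)\,d\nu^t\,dt
\end{equation}
for all $0\le t_1<t_2\le T$ and all nonnegative $\phi\in C^1_c(\Omega)$.
\end{theorem}

If $\btau=\theta\PP$, then $\bH$ is the mean curvature of $\nu^t$ and \eqref{brakke} is Brakke's inequality.

\begin{proof}
Equation \eqref{AC} has the form \eqref{ELL} with $\bmu_\eps=0$ and $\bh_\eps=-\eps\dt\bph_\eps$. For $\phi\in C^1(\overline\Omega)$, the chain rule and \eqref{divT} give
\begin{equation}\label{local}
\frac d{dt}\int_\Omega\phi\,\nu_\eps=\int_\Omega\big(-\eps\phi|\dt\bph_\eps|^2+\nabla\phi\cdot\div\TT_\eps\big).
\end{equation}
The choice $\phi=1$ bounds the energy and $\int_Q\eps|\dt\bph_\eps|^2$. Hence the functions $t\mapsto\int\phi\nu_\eps$ are bounded in $BV(0,T)$, and Helly's theorem gives $\nu^t$ for every $t$.

We now repeat the argument of Subsection~\ref{SS:LIM} with $Y_\eps=(\zeta_\eps,\TT_\eps,\eps\|\dt\bph_\eps\|^2)$. For almost every $t$, the pair $(\zeta^t,\TT^t)$ is a barycenter of limits to which Theorem~\ref{THM:MAIN} applies. All of these have the same energy measure $\nu^t$. For fixed $\nu^t$, properties (i) and (ii) define a weakly$^*$ closed convex set, so the barycenter has them as well.

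By \eqref{divT}, $\div\TT_\eps$ is bounded in $L^2(0,T;L^1)$, and $|\int_QX\cdot\div\TT_\eps|^2\le C\int_Q|X|^2\nu_\eps$ for $X\in C_c(Q;\R^d)$. This gives $\bH$. By Young's inequality and \eqref{alg},
\[
\eps|\dt\bph_\eps|^2\ge2X\cdot\div\TT_\eps-|X|^2\nu_\eps+X\cdot\TT_\eps X .
\]
We insert this into \eqref{local}, integrate over $(t_1,t_2)$ and let $\eps\to0$. The limit of the last term can be dropped because $\TT^t\ge0$. Letting $X\to\bH$ in $L^2(\nu^tdt)$ proves \eqref{brakke}.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{PROP:KEY}}\label{APP}

In this appendix $c$ and $C$ depend only on the dimension. We denote by $G_t$ the heat kernel on $\R^n$, and for an integrable function $f$ we write $f_t:=G_t*f$. The smallest singular value of a matrix is $s(A):=\min_{|\xi|=1}|A\xi|$.

The first lemma expresses the following mechanism (cf.~\cite{GR}). Where the local average of a field with controlled divergence is invertible, its size can change only if its direction changes. The total change of direction over all scales is bounded.

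\begin{lemma}\label{LEM:HEAT}
Let $n\ge1$, $\delta\in(0,1)$ and $L:=(2n+5)\delta^{-3}$. Let $A:\R^n\to\R^{n\times n}$ and $g,\rho:\R^n\to\R$ be integrable, with
\[
\max\{|A|,|\div A|,|g|\}\le\rho,\qquad M:=\int\rho>0 .
\]
Suppose that $g_t\le s(A_t)+\delta\rho_t$ at every point of $\R^n\times(0,1)$ where $\rho_t\le e^LM$. Then
\[
\int g\le3\delta M+\int_{\{\rho\le e^LM\}}g_+ .
\]
\end{lemma}

\begin{proof}
We may assume $M=1$. The field $\omega:=A_t/\rho_t$ is smooth for $t>0$, and $|\omega|\le1$. A direct computation gives $(\dt-\Delta)(\rho_t|\omega|^2)=-2\rho_t|\nabla\omega|^2$. Integrating against spatial cut-offs which tend to $1$, we get
\[
\int_0^1\!\!\int\rho_t|\nabla\omega|^2\le\frac12 .
\]

Define $\Theta(r):=2\delta r+L^{-1}r\ln(1+r)$. Then $0\le\Theta''(r)\le2/(Lr)$, and $\Theta(r)\ge r$ for $r\ge e^L$. Let
\[
D:=\{(y,t)\in\R^n\times(0,1):\ g_t>\Theta(\rho_t)\}.
\]
On $D$ we have $\rho_t<e^L$, because $g_t\le\rho_t$. The assumption then gives $s(\omega)\ge\delta$ on $D$. Since $\omega\nabla\rho_t=(\div A)_t-\rho_t\div\omega$, it follows that $\delta|\nabla\rho_t|\le\rho_t(1+\sqrt n|\nabla\omega|)$ there. Consequently,
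\begin{equation}\label{fisher}
\iint_D\frac{|\nabla\rho_t|^2}{\rho_t}\le\frac{n+2}{\delta^2}.
\end{equation}

By Kato's inequality, $w:=(g_t-\Theta(\rho_t))_+$ satisfies $(\dt-\Delta)w\le1_D\Theta''(\rho_t)|\nabla\rho_t|^2$ in the sense of distributions. The map $(g,\rho)\mapsto(g-\Theta(\rho))_+$ is Lipschitz on $\{|g|\le\rho\}$, so $w$ is continuous in $L^1$ down to $t=0$. Using cut-offs again, together with \eqref{fisher}, we find
\[
\int w(1)\le\int w(0)+\frac{2(n+2)}{L\delta^2}\le\int_{\{\rho\le e^L\}}g_++\frac{2(n+2)}{L\delta^2}.
\]
At $t=1$ we have $\rho_1\le1$, and therefore $\int\Theta(\rho_1)\le2\delta+1/L$. The conclusion follows from $\int g=\int g_1\le\int\Theta(\rho_1)+\int w(1)$.
\end{proof}

\begin{lemma}\label{LEM:POS}
For every $\delta\in(0,1)$ there is $\kappa\in(0,1)$ with the following property. If $A$ is as in Proposition~\ref{PROP:KEY}, $r>0$ and $|E|\le\kappa r^d$, then
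\[
\lambda_1\Big(\int A\Big)\ge-4\delta\int(|A|+r|\div A|)-\int_{\R^d\setminus E}|A| .
\]
\end{lemma}

\begin{proof}
By scaling, let $r=1$. For a unit vector $\xi$, take $g:=-\xi\cdot A\xi$ and $\rho:=|A|+|\div A|$. By concavity, $\ell(A_t)\ge0$. At a point where $g_t>0$, the eigenvalues of $A_t$ thus satisfy $\lambda_2\ge-\lambda_1\ge g_t$. Hence $g_t\le s(A_t)$ everywhere, and Lemma~\ref{LEM:HEAT} applies with $n=d$. Its last term is at most $e^LM|E|+\int_{\R^d\setminus E}|A|$. So $\kappa:=\delta e^{-L}$ works.
\end{proof}

We also need an estimate on the heat kernel. Let $0<r\le R/4$, $|h|\le r$ and $\max\{\sqrt t,|y|\}\ge R$. Then
\begin{equation}\label{gauss}
|G_t(y+h)-G_t(y)|\le C\frac rR\,G_{t+R^2}(y).
\end{equation}
It suffices to bound $R|\nabla G_t(y+h)|/G_{t+R^2}(y)$ for all $|h|\le r$. If $t\ge R^2$, this ratio is at most $C(1+x)e^{x/8-x^2/8}$, where $x:=R|y|/t$. If $t<R^2\le|y|^2$, we use $\frac34|y|\le|y+h|\le\frac54|y|$ and $2t\le t+R^2\le2R^2$. The ratio is then at most
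\[
CR^{n+1}|y|\,t^{-1-n/2}e^{-|y|^2/(64t)}\le C(R/|y|)^{n+1}.
\]
Both expressions are bounded, which proves \eqref{gauss}.

\begin{proof}[Proof of Proposition~\ref{PROP:KEY}]
By scaling, let $r=1$. Put
\[
M:=\int(|A|+|\div A|),\qquad b:=\int_{\R^d\setminus E}|A| .
\]
We may assume $M>0$ and $E\ne\emptyset$. The number $\eta$ will be required to be small in terms of $d$ and $\delta$ only.

\smallskip\noindent{\sc Step 1.}
We replace $A$ by almost positive local averages. Let $\mathcal M$ be the centered maximal operator, and take $\kappa$ from Lemma~\ref{LEM:POS}. For a small $c>0$ to be chosen, the set $U:=\{\mathcal M1_E>c\kappa\}$ is open and bounded, and it contains $E$. Since $\mathcal M1_E(x)\le C\mathcal M1_{\pi_kE}(\pi_kx)$, the maximal inequality in $\R^{d-1}$ gives
\begin{equation}\label{projU}
|\pi_kU|\le C\eta/\kappa .
\end{equation}

Take a Whitney cover of $U$ \cite[Ch.~VI]{Stein}. It consists of balls $B_i=B_{r_i}(x_i)\subset U$ with bounded overlap and $\dist(x_i,\R^d\setminus U)\le Cr_i$. It comes with functions $0\le\phi_i\in C_c^\infty(B_i)$ such that $\sum_i\phi_i=1_U$ and $|\nabla\phi_i|\le C/r_i$. A fixed multiple of $B_i$ contains a point outside $U$, so $|E\cap B_i|\le\kappa r_i^d$ if $c$ is small enough. By \eqref{projU}, all $r_i\le1$ if $\eta$ is small.

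Set $A^i:=\int\phi_iA$ and $M_i:=\int\phi_i|A|$. Lemma~\ref{LEM:POS}, applied to $\phi_iA$ with radius $r_i$, gives numbers $\epsilon_i\ge0$ such that
\begin{equation}\label{almostpos}
A^i+\epsilon_i\II\ge0,\qquad\sum_i\epsilon_i\le C\delta M+b .
\end{equation}

\smallskip\noindent{\sc Step 2.}
Fix $k$, and write $\pi:=\pi_k$, $n:=d-1$ and $a_i^k:=\lambda_1(\pi A^i\pi^\top)$. We claim that
\begin{equation}\label{claim}
\sum_ia_i^k\le12\delta M+b .
\end{equation}
Let $\pi_\#$ denote integration with respect to $x_k$. The field $S:=\pi_\#(\pi A\pi^\top)$ on $\R^n$ satisfies $\div S=\pi_\#(\pi\div A)$. Put $y_i:=\pi x_i$, and let $\psi_i:=1_{\pi B_i}/|\pi B_i|$. For a number $J\ge4$, set
\[
R_i:=Jr_i,\qquad V:=\bigcup_iB_{2R_i}(y_i)\subset\R^n .
\]
On $V$ we have $\mathcal M1_{\pi U}\ge cJ^{-n}$. Hence $|V|\le CJ^n\eta/\kappa$ by \eqref{projU}. Define
\begin{align*}
g&:=\sum_ia_i^k\psi_i-\pi_\#\big(1_{\R^d\setminus U}|A|\big),\\
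\rho&:=\pi_\#(|A|+|\div A|)+\sum_iM_i\psi_i+\sum_iM_iG_{R_i^2}(\cdot-y_i)+\frac M{|V|}1_V .
\end{align*}
Since $|a_i^k|\le M_i$, the function $\rho$ dominates $|S|$, $|\div S|$ and $|g|$. Its integral lies between $M$ and $4M$.

We check the remaining assumption of Lemma~\ref{LEM:HEAT}. Suppose that $\rho_t(y)\le4e^LM$. If $\max\{\sqrt t,|y-y_i|\}<R_i$ for some $i$, then $B_{\sqrt t}(y)\subset V$, and so $\rho_t(y)\ge cM/|V|$. This is impossible when $\eta$ is small in terms of $J$, $\kappa$ and $L$. Therefore \eqref{gauss} applies for every $i$. It shows that, on $\pi B_i$, the kernel $G_t(y-\cdot)$ differs from $G_t(y-y_i)$ by at most $CJ^{-1}G_{t+R_i^2}(y-y_i)$. For a unit vector $\xi\perp e_k$ we deduce that
\[
\int G_t(y-\pi x)\,\phi_i(x)\,\xi\cdot A(x)\xi\,dx\ge a_i^k(\psi_i)_t(y)-CJ^{-1}M_iG_{t+R_i^2}(y-y_i).
\]
Summing over $i$ and adding the contribution of $\R^d\setminus U$, we obtain
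\[
s(S_t(y))\ge\lambda_1(S_t(y))\ge g_t(y)-CJ^{-1}\rho_t(y).
\]

We fix $J$ so that $CJ^{-1}\le\delta$, and then we fix $\eta$. The function $g_+$ vanishes outside $V$, while $\rho\ge M/|V|>4e^LM$ on $V$. Lemma~\ref{LEM:HEAT} thus gives $\int g\le12\delta M$, which implies \eqref{claim}.

\smallskip\noindent{\sc Step 3.}
Let $B\ge0$ be a symmetric matrix, and let $v$ be a unit eigenvector for $\lambda_1(B)$. Then $B\ge\lambda_2(B)(\II-v\otimes v)$, and so $\lambda_1(\pi_kB\pi_k^\top)\ge\lambda_2(B)v_k^2$. We sum over $k$ and take $B=A^i+\epsilon_i\II$. This gives
\[
\ell(A^i)\le\lambda_2(A^i+\epsilon_i\II)\le\sum_{k=1}^da_i^k+d\,\epsilon_i .
\]
By concavity, $\int\phi_i\,\ell(A)\le\ell(A^i)$. Also $\int_{\R^d\setminus U}\ell(A)\le b$. Summing over $i$, and using \eqref{almostpos} and \eqref{claim}, we conclude that $\int\ell(A)\le C\delta M+Cb$.
\end{proof}

\begin{thebibliography}{99}\small

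\bibitem{ADHR} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler, Dimensional estimates and rectifiability for measures satisfying linear PDE constraints, \emph{Geom. Funct. Anal.} 29 (2019).

\bibitem{Bal} S. Baldo, Minimal interface criterion for phase transitions in mixtures of Cahn--Hilliard fluids, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 7 (1990).

\bibitem{Bet} F. Bethuel, Asymptotics for two-dimensional vectorial Allen--Cahn systems, \emph{Acta Math.} 234 (2025).

\bibitem{Bou} G. Bouchitt\'e, Optimization of light structures: the vanishing mass conjecture, in \emph{Homogenization 2001}, Gakk\=otosho, Tokyo, 2003.

\bibitem{BGS} L. Bronsard, H. Garcke, B. Stoth, A multi-phase Mullins--Sekerka system: matched asymptotic expansions and an implicit time discretisation for the geometric evolution problem, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 128 (1998).

\bibitem{CDS} D.-C. Chang, G. Dafni, E. M. Stein, Hardy spaces, BMO, and boundary value problems for the Laplacian on a smooth domain in $\R^n$, \emph{Trans. Amer. Math. Soc.} 351 (1999).

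\bibitem{Chen} X. Chen, Global asymptotic limit of solutions of the Cahn--Hilliard equation, \emph{J. Differential Geom.} 44 (1996).

\bibitem{DP} G. De Philippis, A. Pigati, Michael--Simon inequality for anisotropic energies close to the area via multilinear Kakeya-type bounds, preprint.

\bibitem{DR} G. De Philippis, F. Rindler, On the structure of $\mathcal A$-free measures and applications, \emph{Ann. of Math.} 184 (2016).

\bibitem{EL} C. M. Elliott, S. Luckhaus, A generalised diffusion equation for phase separation of a multi-component mixture with interfacial free energy, IMA Preprint 887, 1991.

\bibitem{EW} R. S. Ellis, K. Wang, Limit theorems for the empirical vector of the Curie--Weiss--Potts model, \emph{Stochastic Process. Appl.} 35 (1990).

\bibitem{FM} J. Fischer, A. Marveggio, Quantitative convergence of the vectorial Allen--Cahn equation towards multiphase mean curvature flow, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 41 (2024).

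\bibitem{GLNS} H. Garcke, K. F. Lam, R. N\"urnberg, A. Signori, One-phase models for chemically active droplets, arXiv:2611.35614.

\bibitem{GFGN} K. Gasior, M. G. Forest, A. S. Gladfelter, J. M. Newby, Modeling the mechanisms by which coexisting biomolecular RNA--protein condensates form, \emph{Bull. Math. Biol.} 82 (2020).

\bibitem{GR} L. Gennaioli, F. Rindler, preprint on concentration phenomena and the vanishing mass conjecture (cited from memory, for attribution only).

\bibitem{GSS} M. Grasselli, L. Scarpa, A. Signori, On a phase field model for RNA-Protein dynamics, arXiv:2203.03258.

\bibitem{GSS2} M. Grasselli, L. Scarpa, A. Signori, Cahn--Hilliard equations with singular potential, reaction term and pure phase initial datum, arXiv:2404.12113.

\bibitem{HT} J. E. Hutchinson, Y. Tonegawa, Convergence of phase interfaces in the van der Waals--Cahn--Hilliard theory, \emph{Calc. Var. Partial Differential Equations} 10 (2000).

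\bibitem{Ilm} T. Ilmanen, Convergence of the Allen--Cahn equation to Brakke's motion by mean curvature, \emph{J. Differential Geom.} 38 (1993).

\bibitem{LS} T. Laux, T. M. Simon, Convergence of the Allen--Cahn equation to multiphase mean curvature flow, \emph{Comm. Pure Appl. Math.} 71 (2018).

\bibitem{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces}, Cambridge University Press, 1995.

\bibitem{RoS} E. Rocca, G. Schimperna, Universal attractor for some singular phase transition systems, \emph{Phys. D} 192 (2004).

\bibitem{RS} M. R\"oger, R. Sch\"atzle, On a modified conjecture of De Giorgi, \emph{Math. Z.} 254 (2006).

\bibitem{RT} M. R\"oger, Y. Tonegawa, Convergence of phase-field approximations to the Gibbs--Thomson law, \emph{Calc. Var. Partial Differential Equations} 32 (2008).

\bibitem{Smy} P. Smyrnelis, Gradient estimates for semilinear elliptic systems and other related results, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 145 (2015).

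\bibitem{Stein} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{Ton} Y. Tonegawa, A diffused interface whose chemical potential lies in a Sobolev space, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 4 (2005).

\bibitem{Val} M. Valadier, Young measures, in \emph{Methods of Nonconvex Analysis}, Lecture Notes in Math. 1446, Springer, 1990.

\end{thebibliography}

\end{document}
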